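\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ham}{\mathrm{Ham}^c}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Independent bi-invariant metrics on contactomorphisms of $\R^{2n}\times S^1$]
{Independent integer valued bi-invariant metrics on the group of contactomorphisms of $\R^{2n}\times S^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
Sandon's construction \cite{S2} gives, for every coefficient field, an unbounded integer valued bi-invariant metric on $\mathrm{Cont}_0^c(\R^{2n}\times S^1)$. We show that for $n\geq 2$ the metrics coming from different characteristics are independent of each other. The group thus carries a continuum of coarsely distinct metrics of this kind, and Sandon's metric is not equivalent to the fragmentation metric. For $n=1$ all characteristics give equivalent metrics. We also show that for no $n\geq1$ does the group have a stably unbounded bi-invariant metric.
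\end{abstract}

\maketitle

\section{Introduction}

Viterbo \cite{V1} extracted from generating functions two numbers $c^+$ and $c^-$ attached to a compactly supported Hamiltonian symplectomorphism of $\R^{2n}$, and showed that $c^+-c^-$ is a conjugation invariant norm. Building on work of Bhupal \cite{B}, Sandon \cite{S1,S2} carried these numbers over to the identity component $\cG=\mathrm{Cont}_0^c(\R^{2n}\times S^1)$ of the group of compactly supported contactomorphisms. She proved that
$$d(\phi,\psi)=\lceil c^+(\phi\psi^{-1})\rceil-\lfloor c^-(\phi\psi^{-1})\rfloor$$
is an unbounded bi-invariant metric on $\cG$. It is compatible\footnote{A metric $d$ is compatible with a partial order $\leq$ if $a\leq b\leq c$ implies $d(a,b)\leq d(a,c)$.} with the Bhupal order, and with the order $\preceq$ defined by non-negative contact isotopies. She also observed that $d$ is not stably unbounded: $d(\phi^k,\id)/k\to0$ for every $\phi$.

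Further metrics on contactomorphism groups were found by Zapolsky \cite{Z}, Colin and Sandon \cite{CS}, and Fraser, Polterovich and Rosen \cite{FPR}, and some of them are stably unbounded for other contact manifolds. On $\cG$, Arlove \cite{A} computed the metrics of \cite{CS,FPR} on explicit families, where they nearly agree, and asked whether they are equivalent. Serraille and Stojisavljevi\'c \cite{SS} bounded $d$ by twice the fragmentation metric. These results leave room for two possibilities: that $d$ already captures the large scale geometry of $\cG$, or that some other metric on $\cG$ is stably unbounded. We exclude the first for $n\geq2$ and the second for all $n\geq 1$.

The definition of $c^\pm$ involves homology over a field, of which only the characteristic matters. Let $\cP=\{0,2,3,5,\dots\}$ be the set of characteristics, and let $d_\kappa$ be Sandon's metric in characteristic $\kappa\in\cP$. For an open set $\cU\subset\R^{2n}\times S^1$ let $\cG(\cU)\subset\cG$ consist of the time-1 maps of isotopies compactly supported in $\cU$. Let $Z(R)\subset\R^{2n}$ be the product of a disc of area $R$ with $\R^{2n-2}$.

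\begin{thm}\label{main}
\leavevmode
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item Let $n\geq2$, and let $m:\cP\to\{2,3,4,\dots\}$ be any function with $m(\kappa)=m(0)$ for all but finitely many $\kappa$. Then there is $\phi\in\cG$ such that $d_\kappa(\phi,\id)=m(\kappa)$ for every $\kappa\in\cP$.
\item Let $n=1$. Then $d_\kappa\leq 9\,d_{\kappa'}$ for all $\kappa,\kappa'\in\cP$.
\item Let $n\geq1$. For every bi-invariant metric on $\cG$ there is a constant $C$ such that $\cG(Z(R)\times S^1)$ has diameter at most $C(R+1)$ for all $R>0$. In particular no bi-invariant metric on $\cG$ is stably unbounded.
\end{enumerate}
\end{thm}

The hypothesis on $m$ in (i) is necessary up to an error of $2$ (Remark \ref{necessary}), and the linear growth in (iii) is attained by each $d_\kappa$ \cite[Section 6]{S2}. Part (i) and its proof give the following.

\begin{cor}\label{cor}
Let $n\geq2$.
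\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item For every non-empty set $P$ of primes, $d_P=\sup_{\kappa\in P}d_\kappa$ is an unbounded integer valued bi-invariant metric on $\cG$, compatible with $\preceq$. The metric $d_P$ is bounded on the balls of $d_{P'}$ if and only if $P\subset P'$.
\item For every $\kappa\in\cP$, the fragmentation norm is unbounded on the closed $d_\kappa$-ball of radius $2$.
\item Over any field, the Hofer norm on $\Ham(\R^{2n})$ is unbounded on every ball of the Viterbo metric.
\end{enumerate}
\end{cor}

The last statement strengthens, for $n\geq2$, the result of Sorrentino and Viterbo \cite{SV} that the two metrics differ. We do not decide whether the fragmentation metric is equivalent to $d_\kappa$ when $n=1$, or to $\sup_\kappa d_\kappa$ when $n\geq2$.

That the minimax value of a single function can depend on the field was shown by Wei \cite{W}, using an example of Laudenbach. The closest work on spectral norms is that of Kawamoto and Shelukhin \cite{KaS}. They proved that on $\mathbb{C}P^n$, $n\geq 2$, the norm over $\mathbb{Z}$ is unbounded, whereas the norms over fields are all bounded. Our proof of (i) produces a field dependent minimax value for a Lagrangian in $T^*\T^n$, and amplifies it by means of Viterbo's symplectic homogenization \cite{V2}. Part (ii) rests on a theorem of Chekanov and Pushkar' \cite{CP}. Part (iii) adapts Sikorav's displacement trick \cite{Si}, in the algebraic form due to Burago, Ivanov and Polterovich \cite{BIP}.

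Section \ref{prel} fixes the set-up, and Section \ref{fibers} compares a generating function with its restrictions to the fibers. The basic example is built in Section \ref{example} and amplified in Section \ref{homog}. The three parts of Theorem \ref{main} are proved in Sections \ref{indep}, \ref{dim3} and \ref{stable}.

\section{Generating functions over a field}\label{prel}

Homology is taken over a field of characteristic $\kappa$, which we write as a subscript when needed. All constants and all objects that we construct are independent of $\kappa$.

Let $X$ be a closed connected oriented manifold, possibly a point. A function $f:X\times\R^N\to\R$ is \textit{quadratic at infinity} if $f=\cQ+B$, where $\cQ$ is a non-degenerate quadratic form on $\R^N$ and $dB$ is bounded. Put $f^t=\{f\leq t\}$, write $f^{-\infty}$ for $f^{-T}$ with $T$ large, and consider
$$i_t:H_*(f^t,f^{-\infty})\longrightarrow H_*(X\times\R^N,f^{-\infty}).$$
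The target is a shifted copy of $H_*(X)$. The numbers
$$c^-(f)=\inf\{\,t\mid i_t\neq0\,\},\qquad c^+(f)=\inf\{\,t\mid i_t\text{ is onto}\,\}$$
are Viterbo's invariants $c(1,f)$ and $c(\mu,f)$. If $X$ is a point they coincide, and we denote them by $\ell(f)$. The \textit{boundary depth} $\beta(f)$ is the infimum of the $r\geq0$ such that, for all $t$, the kernel of $i_t$ maps to zero in $H_*(f^{t+r},f^{-\infty})$. For $S:X\times\R^N\to\R$ and $b\in X$ we write $S_b=S(b,\cdot)$. The following facts are standard (see \cite{V1}); the second is Poincar\'e duality and the third is the K\"unneth formula.
\begin{itemize}
\item[(P1)] If $f-g$ is bounded then $c^\pm(f)-c^\pm(g)\leq\sup(f-g)$ and $|\beta(f)-\beta(g)|\leq2\sup|f-g|$.
\item[(P2)] $c^\pm(-f)=-c^\mp(f)$ and $\beta(-f)=\beta(f)$.
\item[(P3)] $c^\pm(f\oplus g)=c^\pm(f)+c^\pm(g)$ for functions of separate variables.
\item[(P4)] $c^\pm(S)$ are critical values of $S$, and $c^-(S)\leq\ell(S_b)\leq c^+(S)$ for all $b$.
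\end{itemize}

\begin{lemma}\label{speed}
Let $f_s=\cQ+B_s$, $s\in[0,1]$, be a smooth family with $dB_s$ uniformly bounded and $\partial_sf_s$ of at most linear growth. If $|\partial_sf_s|\leq r$ at all critical points of $f_s$, then $|c^\pm(f_1)-c^\pm(f_0)|\leq r$ and $|\beta(f_1)-\beta(f_0)|\leq2r$.
\end{lemma}

\begin{proof}
Let $r'>r$, and let $\rho:\R\to[-r',r']$ be smooth and equal to the identity near $[-r,r]$. The vector field $\big(\rho(\partial_sf_s)-\partial_sf_s\big)\nabla f_s/|\nabla f_s|^2$ vanishes near the critical points. It is bounded, because $|\nabla f_s|$ grows linearly. Its flow $\theta_s$ satisfies $|\partial_s(f_s\circ\theta_s)|\leq r'$. Hence $|f_1\circ\theta_1-f_0|\leq r'$, and we conclude as in (P1).
\end{proof}

A Legendrian submanifold of $J^1X$ isotopic to the 0-section has a generating function quadratic at infinity (g.f.q.i.) $S:X\times\R^N\to\R$ \cite{Ch2,C}. It is unique up to stabilization and fiber preserving diffeomorphism \cite{V1,Th}; see also \cite{S1}. Therefore $c^\pm(S)$, $\ell(S_b)$ and $\beta(S_b)$ depend only on the Legendrian.

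We use the contact form $dz-ydx$, and lift $\phi\in\cG$ to a map $(\phi_1,\phi_2,\phi_3)$ of $\R^{2n+1}$ with conformal factor $e^g$. Following \cite{S2}, $c^\pm(\phi)$ are the invariants of the Legendrian submanifold of $J^1(S^{2n}\times S^1)$ that compactifies
\begin{equation}\label{graph}
\Gamma_\phi(x,y,z)=\big(x,\phi_2,z;\ \phi_2-e^gy,\ x-\phi_1,\ e^g-1;\ x\phi_2-\phi_1\phi_2+\phi_3-z\big).
\end{equation}
The proofs in \cite{S1,S2} are valid over every field, and this defines the metrics $d_\kappa$. For $\varphi\in\Ham(\R^{2n})$ the numbers $c^\pm(\varphi)$ are defined in the same way over $S^{2n}$, and they equal those of the lift of $\varphi$ to $\cG$. By \cite{V1} they satisfy $c^-\leq0\leq c^+$ and
\begin{equation}\label{triangle}
c^+(\varphi\psi)\leq c^+(\varphi)+c^+(\psi),\qquad c^-(\varphi\psi)\geq c^-(\varphi)+c^-(\psi),\qquad c^-(\varphi)=-c^+(\varphi^{-1}).
\end{equation}
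Conjugation by a homothety of ratio $t$ multiplies them by $t^2$.

We will need explicit generating functions, which come from the method of broken geodesics \cite{Ch1}. Put $q=y$ and $p=-x$, so that Hamilton's equations read $\dot q=-\partial_pH$, $\dot p=\partial_qH$. A \textit{symbol} of a symplectomorphism $(q,p)\mapsto(Q,P)$ is a function $\sigma(Q,p;w)=\cQ(w)+B(Q,p;w)$, with $B$ and $dB$ bounded, that generates the Lagrangian $\{(Q,p;P-p,q-Q)\}\subset T^*\R^{2n}$. This Lagrangian is the symplectic version of (\ref{graph}). If $\sigma_1,\sigma_2$ are symbols of $\varphi_1,\varphi_2$ then
\begin{equation}\label{comp}
\sigma_2(Q,p+\eta;w_2)+\sigma_1(Q-\xi,p;w_1)+\langle\xi,\eta\rangle
\end{equation}
is a symbol of $\varphi_2\varphi_1$, with fiber variables $\xi,\eta,w_1,w_2$. A \textit{step} is a function $h(Q,p)$ with $h$ and $dh$ bounded and $\sup\|D^2h\|<1$. It is a symbol, without fiber variables, of a symplectomorphism $\varphi_h$. By (\ref{comp}), the product $\varphi_{h_r}\cdots\varphi_{h_1}$ has a symbol
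\begin{equation}\label{word}
\cQ(w)+\sum_{j=1}^rh_j(Q+A_jw,\ p+A_j'w),
\end{equation}
where $\cQ$ and the linear maps $A_j,A_j'$ depend only on $r$ and $n$.

For $n\geq2$ let $\cH$ be the group of time-1 maps of Hamiltonians on $\R^{2n}$ that are $\mathbb{Z}^n$-periodic in $q$ and vanish for large $|p|$. Its elements are the products of steps that are periodic in $Q$ and vanish for large $|p|$. Symbols of $\varphi\in\cH$ will always be periodic in $Q$, and normalized so that their fiber critical value is $0$ for large $|p|$. For fixed $p$, the function $\sigma(\cdot,p;\cdot)$ is then a g.f.q.i. of a Legendrian $\Lambda_p(\varphi)\subset J^1\T^n$ which does not depend on $\sigma$. It lifts the embedded Lagrangian $\varphi(\T^n\times\{p\})$, translated by $-p$. We denote its invariants by $c^\pm(\varphi;p)$. For each $p$ they satisfy (\ref{triangle}), by the same proof \cite{V1,MVZ}. Formula (\ref{comp}) at $p=0$ generates $\Lambda_0(\varphi_2\varphi_1)$ even if $\sigma_1(\cdot,0;\cdot)$ is replaced by another g.f.q.i. of $\Lambda_0(\varphi_1)$.

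\section{The invariants $c^+$ and $c^-$ and the fibers}\label{fibers}

The three lemmas of this section are versions of known results. The first is the argument behind Viterbo's inverse reduction inequality \cite{V3}, and the second is the inequality of Kislev and Shelukhin \cite{KiS}. The third is Viterbo's conjecture for tori, proved by Shelukhin \cite{Sh} and, by the method used below, by Guillermou and Vichery \cite{GV} and Viterbo \cite{V3}. We give proofs because we need constants that do not depend on the field. Throughout, $M$ is closed, connected and oriented.

\begin{lemma}\label{local}
Let $S:M\times X\times\R^N\to\R$ be quadratic at infinity, with $\dim M=m$. Suppose that for all $b\in M$ the restriction $S_b$ to $\{b\}\times X\times\R^N$ satisfies $a\leq c^-(S_b)$, $c^+(S_b)\leq a'$ and $\beta(S_b)\leq r$. Then
$$a-(m+1)r\leq c^-(S),\qquad c^+(S)\leq a'+(m+1)r.$$
\end{lemma}

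\begin{proof}
By (P2) it suffices to prove the first inequality. Fix $\delta>0$ and put $r'=r+3\delta$. For an open set $U\subset M$ let $H^t(U)$ be the homology of the part of $(S^t,S^{-\infty})$ lying over $U$. Call $U$ small if there is $b$ with $|S_{b'}-S_b|\leq\delta$ for all $b'\in U$. If $U$ is small and $t+r'<a$, the map $H^t(U)\to H^{t+r'}(U)$ factors through the map induced by
$$U\times(S_b^{t+\delta},S_b^{-\infty})\subset U\times(S_b^{t+r+2\delta},S_b^{-\infty}),$$
and so it vanishes. The same holds for disjoint unions of small open sets.

Using a fine triangulation, write $M=U_0\cup\dots\cup U_m$ with each $U_j$ such a disjoint union, and put $V_j=U_0\cup\dots\cup U_j$. We claim that $H^t(V_j)\to H^{t+(j+1)r'}(V_j)$ vanishes if $t+(j+1)r'<a$. The Mayer--Vietoris boundary of a class in $H^t(V_j)$ lies in $H^t(V_{j-1}\cap U_j)$, so it dies at level $t+r'$. At that level the class therefore comes from $H^{t+r'}(V_{j-1})\oplus H^{t+r'}(U_j)$, and by induction it dies at level $t+r'+jr'$. For $j=m$ the claim gives $c^-(S)\geq a-(m+1)r'$.
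\end{proof}

We say that $S:M\times\R^N\to\R$ \textit{generates an embedded Lagrangian} if the map $(b,w)\mapsto(b,\partial_bS)$ is injective on the set of fiber critical points. In this case $0$ is the only critical value of
$$D(b,w,w')=S(b,w)-S(b,w').$$

\begin{lemma}\label{depth}
If $S$ is quadratic at infinity and generates an embedded Lagrangian, then $\beta(S_b)\leq c^+(S)-c^-(S)$ for all $b\in M$.
\end{lemma}

\begin{proof}
Take $a>c^+(S)$ and $a'<c^-(S)$, and put $r=a-a'$ and $E=M\times\R^N\times\R^N$. Since $D$ has no positive critical value, $H^N(E,\{D>r\})\cong H^0(M)$ is one-dimensional. It contains the image $\Delta$ of the Thom class of the diagonal $\{w=w'\}$.

By the choice of $a$ and $a'$, the Thom classes of the positive and negative directions of $\cQ$ lift to classes $\alpha\in H^*(M\times\R^N,\{S>a\})$ and $\alpha'\in H^*(M\times\R^N,\{S<a'\})$. Pull back $\alpha$ by $(b,w)$ and $\alpha'$ by $(b,w')$. Their cup product $\nu$ has degree $N$ and is defined relative to $\{S(b,w)>a\}\cup\{S(b,w')<a'\}$, a set which contains $\{D>r\}$. It takes the value $\pm1$ on the product, in one fiber, of a maximal positive and a maximal negative subspace of $\cQ$. Hence $\nu\neq0$ in $H^N(E,\{D>r\})$, and $\Delta$ is a multiple of $\nu$.

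Now let $f=S_b$, let $T$ be large, and let $z\in H_*(f^t,f^{-T})$ lie in the kernel of $i_t$. For $\zeta\in H_*(\{f>-T+r\},\{f>t+r\})$ of complementary degree, $\zeta\times z$ is a cycle relative to $\{D>r\}$, and $\langle\Delta,\zeta\times z\rangle$ is, up to sign, the intersection number of $\zeta$ and $z$. On the other hand $\langle\nu,\zeta\times z\rangle=0$. Indeed, if $t<a'$ then $z$ is supported in $\{f<a'\}$. If $t\geq a'$ then $\zeta$ is a cycle relative to $\{f>a\}$, while $z$ vanishes in $H_*(\R^N,\{f<a'\})$. Thus $z$ has zero intersection with every $\zeta$. If $t+r$ is a regular value of $f$, duality shows that $z$ vanishes in $H_*(f^{t+r},f^{-\infty})$. Since $r$ can be any number greater than $c^+(S)-c^-(S)$, the lemma follows.
\end{proof}

\begin{lemma}\label{torus}
Let $S:\T^n\times\R^N\to\R$ be quadratic at infinity and generate an embedded Lagrangian contained in $\{|p|\leq R\}$. Then $c^+(S)-c^-(S)\leq C_nR$, where $C_n=(2n+3)\sqrt n/2$.
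\end{lemma}

\begin{proof}
For $v\in\R^n$ put $D_v(q,w,w')=S(q+v,w)-S(q,w')$. The only critical value of $D_0$ is $0$, so $c^\pm(D_0)=\beta(D_0)=0$. At the critical points of $D_{sv}$ we have $|\partial_sD_{sv}|\leq R|v|$. Every point of $\T^n$ is represented by some $v$ with $R|v|\leq\rho:=R\sqrt n/2$, so Lemma \ref{speed} gives $|c^\pm(D_v)|\leq\rho$ and $\beta(D_v)\leq2\rho$. By Lemma \ref{local}, the function $(v,q,w,w')\mapsto D_v(q,w,w')$ on $\T^n\times\T^n\times\R^{2N}$ has $c^+\leq(2n+3)\rho$. After a change of coordinates this function is $S\oplus(-S)$, and we conclude by (P2) and (P3).
\end{proof}

\section{A minimax value that depends on the characteristic}\label{example}

Let $n\geq2$, and fix an integer $k\geq2$. We write $\kappa\mid k$ if $\kappa$ is a prime dividing $k$, and $\kappa\nmid k$ otherwise.

\begin{prop}\label{gadget}
For every $\eps>0$ there are smooth functions $F,G$ on $\R^n$, constant outside a compact set, such that $f(\xi,\eta)=F(\xi)+G(\eta)+\langle\xi,\eta\rangle$ satisfies $|\ell_\kappa(f)|\leq\eps$ if $\kappa\mid k$, and $|\ell_\kappa(f)-1|\leq\eps$ if $\kappa\nmid k$.
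\end{prop}

\begin{proof}
We first define a model function on a product of two trees, then find four cycles adapted to it, and finally extend it to $\R^{2n}$.

\textit{The model.} Let $e_0,\dots,e_k$ be the $(k+1)$-th roots of unity in $\mathbb{C}=\R^2\subset\R^n$. Define arcs $Y_j:[0,2]\to\R^n$ by
$$Y_j(s)=se_j\quad(s\leq1),\qquad Y_j(s)=se^{\sqrt{-1}\,\pi(s-1)}e_j\quad(s\geq1).$$
The arc $Y_j$ ends at $-2e_j$, and the arcs meet only at $0$. Let $Y$ be their union. Choose $s_0\in(1,2)$ and $\lambda\in[0,1)$ such that $\langle e_i,Y_j(s)\rangle\leq\lambda$ whenever $i\neq j$ and $s\leq s_0$. Put $t_1=1/(1-\lambda)$. Let $G_0:Y\to[-t_1,1]$ be continuous, equal to $1$ for $|\eta|\leq(1+s_0)/2$ and to $-t_1$ for $|\eta|\geq s_0$. The compact set $Y'_i=Y\setminus Y_i((s_0,2])$ does not contain $-2e_i$, so there is $t_2>t_1$ with $t_2(2+\langle e_i,\eta\rangle)\geq1$ on $Y'_i$ for all $i$.

Let $X=\bigcup_i[0,t_2]e_i$. Define $F_0:X\to\R$ by $F_0(te_i)=-t$ for $t\leq t_1$ and $F_0(t_2e_i)=t_1+2t_2$, extending affinely in between. Then $-t\leq F_0(te_i)\leq t_1+2t$. Direct substitution shows that $f_0=F_0(\xi)+G_0(\eta)+\langle\xi,\eta\rangle$ has the following properties on $X\times Y$.
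\begin{itemize}
\item[(a)] $f_0(te_i,-2e_j)\leq0$ if $i=j$ or $t\leq t_1$.
\item[(b)] $f_0(t_1e_i,Y_j(s))\leq0$ if $i\neq j$.
\item[(c)] $f_0(0,\eta)\leq1$, with equality if $|\eta|\leq(1+s_0)/2$.
\item[(d)] $f_0(te_i,e_i)\geq1$.
\item[(e)] $f_0(t_2e_i,\eta)\geq0$, and $f_0(t_2e_i,\eta)\geq1$ if $\eta\in Y_i'$.
\end{itemize}

\textit{The cycles.} Call the graph of a continuous map $\R^n\to Y$, $\xi\mapsto\eta$, \textit{horizontal}, and the graph of a continuous map $\R^n\to X$, $\eta\mapsto\xi$, \textit{vertical}. A fine triangulation of $\R^n$ turns these graphs into locally finite cycles. Let $\tau>0$ be small; $o(1)$ denotes a quantity that tends to $0$ with $\tau$.

Let $Z_1$ be a horizontal graph with $\eta(te_i)=-2e_i$ for $\tau\leq t\leq t_2$ and all $i$. It exists because $Y$ is a tree. By (a) and (c), $f_0\leq1+o(1)$ on $Z_1\cap(X\times Y)$.

Suppose that $\kappa\mid k$. Let $\rho_i:\R^n\to[0,1]$ be continuous, equal to $1$ near $I_i=[t_1+\tau,t_2]e_i$, and supported in the open $\tau$-neighborhood of $I_i$. Let $Z_0$ be the sum of the $k+1$ horizontal graphs of
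$$\eta_j(\xi)=Y_j\Big(2-2\sum_{i\neq j}\rho_i(\xi)\Big),\qquad j=0,\dots,k.$$
Near $I_i$ the $k$ maps $\eta_j$ with $j\neq i$ vanish, so these parts of their graphs cancel modulo $\kappa$. Consider a remaining point $(te_i,\eta_j(te_i))$. Either $i=j$ or $t\leq t_1$, and (a) applies; or $i\neq j$ and $t_1<t\leq t_1+\tau$, and (b) applies up to $o(1)$. Hence $f_0\leq o(1)$ on the part of the support of $Z_0$ in $X\times Y$.

Let $Z_0'=\{t_2e_0\}\times\R^n$. By (e), $f_0\geq0$ on $Z_0'\cap(X\times Y)$.

Finally, let $\rho_i':\R^n\to[0,1]$ be continuous, equal to $1$ near $I_i'=Y_i([1+\tau,2])$, and supported in the open $\tau$-neighborhood of $I_i'$. Let $Z_1'$ be the vertical graph of $\xi(\eta)=t_2\sum_i\rho_i'(\eta)e_i$ minus the $k+1$ vertical graphs $\{t_2e_i\}\times\R^n$. The parts near $\{t_2e_i\}\times I_i'$ cancel. A remaining point of the first graph with $\eta\in Y$ has $|\eta|\leq1+\tau$. Either $\xi=0$ and (c) applies, or $\xi=te_i$ and $\eta=e_i+o(1)$, and (d) applies up to $o(1)$. On the remaining part of $\{t_2e_i\}\times Y$ we have $\eta\in Y_i'$, and (e) applies. Hence $f_0\geq1-o(1)$ on the part of the support of $Z_1'$ in $X\times Y$. We fix $\tau$ so that all the terms $o(1)$ are less than $\eps/4$.

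\textit{The extension.} For $L>\max(2,t_2)$ consider the $L$-Lipschitz functions
$$F_L(\xi)=\max_{\xi'\in X}\big(F_0(\xi')-L|\xi-\xi'|\big),\qquad G_L(\eta)=\min_{\eta'\in Y}\big(G_0(\eta')+L|\eta-\eta'|\big),$$
and $f_L=F_L+G_L+\langle\xi,\eta\rangle$. Then
\begin{align*}
f_L(\xi,\eta)&\leq\max_{\xi'\in X}\big(f_0(\xi',\eta)-(L-2)|\xi-\xi'|\big)&&\text{on }\R^n\times Y,\\
f_L(\xi,\eta)&\geq\min_{\eta'\in Y}\big(f_0(\xi,\eta')+(L-t_2)|\eta-\eta'|\big)&&\text{on }X\times\R^n.
\end{align*}
By compactness of $X\times Y$, for large $L$ we have $f_L\leq c+\eps/2$ on the support of $Z_c$, and $f_L\geq c-\eps/2$ on the support of $Z_c'$, for $c=0,1$. Let $F,G$ be smooth $L$-Lipschitz functions within $\eps/4$ of $F_L,G_L$, and let $f=F+G+\langle\xi,\eta\rangle$.

The function $f$ is quadratic at infinity. It tends to $-\infty$ at infinity on $\R^n\times Y$, and to $+\infty$ on $X\times\R^n$. As $X$ and $Y$ are contractible, all horizontal graphs define the same class in $H_n(\R^{2n},f^{-\infty})$, and all vertical graphs define the same class in $H_n(\R^{2n},(-f)^{-\infty})$. These two classes have intersection number $\pm1$, so they are generators. The cycles $Z_1$, $Z_0$, $Z_0'$, $Z_1'$ represent respectively $1$, $k+1$, $1$ and $-k$ times a generator. Using (P2), we get $-\eps\leq\ell_\kappa(f)\leq1+\eps$ for all $\kappa$ from $Z_0'$ and $Z_1$. We get $\ell_\kappa(f)\leq\eps$ for $\kappa\mid k$ from $Z_0$, and $\ell_\kappa(f)\geq1-\eps$ for $\kappa\nmid k$ from $Z_1'$.

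It remains to make $F$ and $G$ constant at infinity, where they tend to $-\infty$ and $+\infty$. Truncate them smoothly, keeping them $L$-Lipschitz and unchanged on the ball of radius $L$. Along the linear interpolation all critical points satisfy $|\xi|,|\eta|\leq L$, so $\ell_\kappa(f)$ does not change by Lemma \ref{speed}.
\end{proof}

Call $m:\cP\to\{0,1\}$ \textit{elementary} if, for some $k\geq2$, it is the indicator function of $\{\kappa\mid k\}$ or of $\{\kappa\nmid k\}$.

\begin{cor}\label{seed}
For every elementary $m$ and every $\eps>0$ there is $\psi\in\cH$ whose symbols satisfy $|\ell_\kappa(\sigma(0,0;\cdot))-m(\kappa)|\leq\eps$ for all $\kappa$.
\end{cor}

\begin{proof}
The function $1-f(\xi,-\eta)$ has the same form as $f$. By (P2) and Proposition \ref{gadget} we may thus assume that $|\ell_\kappa(f)-m(\kappa)|\leq\eps$. Moving a constant from $G$ to $F$, we make $G$ compactly supported. After a substitution $(\xi,\eta)\mapsto(t\xi,\eta/t)$ with $t$ large, $F$ is constant for $|\xi|\geq1/4$ and $|\nabla G|\leq1/4$. Replace $F$ by the periodic function that agrees with it on $[-\frac12,\frac12]^n$. This does not change $\ell_\kappa(f)$, by Lemma \ref{speed}, because along the linear interpolation critical points have $|\xi|\leq1/4$.

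Let $\psi_1$ be the time-1 map of $F(-q)$, cut off at momenta larger than $\sup|\nabla F|$, and let $\psi_2$ be the time-1 map of $G(p)$. Then $F(-Q)$ generates $\Lambda_0(\psi_1)$ and $G(p)$ is a symbol of $\psi_2$. By (\ref{comp}), $\Lambda_0(\psi_2\psi_1)$ is generated by $F(\xi-Q)+G(\eta)+\langle\xi,\eta\rangle$, which is $f$ at $Q=0$. By uniqueness of generating functions we can take $\psi=\psi_2\psi_1$.
\end{proof}

\section{Homogenization}\label{homog}

Let $\varphi\in\cH$ be a product of steps $h_j$ that vanish for $|p|\geq R$. For every $k$ the Lagrangian underlying $\Lambda_p(\varphi^k)$ lies in the region where the momentum is at most $2R$. So $c^+(\varphi^k;p)-c^-(\varphi^k;p)\leq2C_nR$ by Lemma \ref{torus}. Together with (\ref{triangle}) this shows that $c^+(\varphi^k;p)/k$ and $c^-(\varphi^k;p)/k$ have a common limit $\bar c(\varphi;p)$, and that
\begin{equation}\label{sandwich}
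k\,\bar c(\varphi;p)-2C_nR\leq c^-(\varphi^k;p)\leq k\,\bar c(\varphi;p)\leq c^+(\varphi^k;p)\leq k\,\bar c(\varphi;p)+2C_nR.
\end{equation}
This limit is the homogenized Hamiltonian of \cite{V2,MVZ}. It vanishes for $|p|\geq R$. By (\ref{word}) and (P1) it is Lipschitz in $p$, with constant $\sum_j\sup|\partial_ph_j|$. By (\ref{triangle}) and (\ref{sandwich}), given $\varphi_1,\dots,\varphi_r\in\cH$ there is $C$ such that
\begin{equation}\label{additive}
\Big|\,\bar c(\varphi_1^{k_1}\cdots\varphi_r^{k_r};p)-\sum_jk_j\,\bar c(\varphi_j;p)\Big|\leq C
\end{equation}
for all positive integers $k_j$, all $p$ and all $\kappa$.

The next lemma turns the minimax value of a single fiber into a growth rate.

\begin{lemma}\label{amplify}
Let $\psi\in\cH$ have symbol $\sigma$, and put $\ell_\kappa=\ell_\kappa(\sigma(0,0;\cdot))$. For every $\eps>0$ there are $\varphi,\varphi'\in\cH$ such that $|\bar c_\kappa(\varphi;0)+\bar c_\kappa(\varphi';0)-\ell_\kappa|\leq\eps$ for all $\kappa$.
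\end{lemma}

\begin{proof}
Write $\sigma=\cQ+B$ and put $M=2\sup|B|$. Let $u:\R^n\to[0,M]$ be supported near $0$, with $u(0)=M$. Let $v:\T^n\to[0,M]$ vanish near $0$ and equal $M$ outside a slightly larger neighborhood. Since $B$ is Lipschitz, we can take the neighborhoods so small that, for all $Q,p,w$,
\begin{equation}\label{saddle}
\sigma(Q,0;w)+v(Q)\geq\sigma(0,0;w)-\eps,\qquad\sigma(0,p;w)+u(p)\leq\sigma(0,0;w)+M+\eps.
\end{equation}
Let $U$ be the time-1 map of $u(p)$. Then $\sigma(Q,p;w)+u(p)$ is a symbol of $\psi U$, and $\bar c(U^{-1};0)=-M$. Let $V_t$ be the flow of $v(q)$, cut off at momenta so large that the cut-off does not affect the trajectories starting on $\psi(\T^n\times\{0\})$ for $t\in[0,1]$. Put $\varphi=V_1\psi U$ and $\varphi'=U^{-1}$.

The Legendrian $\Lambda_0(\varphi)$ is generated by $\sigma(Q,0;w)+M+v(Q)$. By (\ref{saddle}), (P1) and (P3) we get $\bar c(\varphi;0)\geq c^-(\varphi;0)\geq\ell_\kappa+M-\eps$.

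For the opposite bound, given $\chi\in\cH$ let $S$ be a g.f.q.i. of $\Lambda_0(\chi)$ and put $\ell(\chi)=\ell(S(0;\cdot))$. By (\ref{comp}) and (\ref{saddle}), $\ell(\psi U\chi)$ is the minimax value of
$$\sigma(0,\eta;w)+u(\eta)+S(-\xi;w')+\langle\xi,\eta\rangle\ \leq\ \sigma(0,0;w)+M+\eps+S(-\xi;w')+\langle\xi,\eta\rangle.$$
The critical points of $S(-s\xi;w')+\langle\xi,\eta\rangle$ have $\xi=0$. By Lemma \ref{speed} its minimax value is independent of $s\in[0,1]$, and so equals $\ell(\chi)$. Hence $\ell(\psi U\chi)\leq\ell_\kappa+M+\eps+\ell(\chi)$.

Moreover $\ell(V_1\chi)=\ell(\chi)$ for every $\chi$. Indeed the Hamiltonian of $V_t$ vanishes near the fiber over $0$, so the points of $\Lambda_0(V_t\chi)$ over $0$ do not depend on $t$. The continuous function $t\mapsto\ell(V_t\chi)$ takes values in the set of their heights, which has measure zero. By induction and (P4) we obtain $c^-(\varphi^k;0)\leq\ell(\varphi^k)\leq k(\ell_\kappa+M+\eps)$, and thus $\bar c(\varphi;0)\leq\ell_\kappa+M+\eps$.
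\end{proof}

Lemma \ref{amplify} gives no information for $p\neq0$. We gain control there by averaging over many scales.

\begin{prop}\label{average}
For every elementary $m$ and every $\eps>0$ there are $\Psi\in\cH$ and $K>0$ such that, for all $\kappa$ and $p$,
$$-\eps K\leq\bar c_\kappa(\Psi;p)\leq(m(\kappa)+\eps)K,\qquad\bar c_\kappa(\Psi;0)\geq(m(\kappa)-\eps)K.$$
\end{prop}

\begin{proof}
By Corollary \ref{seed} and Lemma \ref{amplify} there are $\varphi,\varphi'\in\cH$ such that $g_\kappa=\bar c_\kappa(\varphi;\cdot)+\bar c_\kappa(\varphi';\cdot)$ satisfies $|g_\kappa(0)-m(\kappa)|\leq\eps/3$. There are $L$ and $R$ such that every $g_\kappa$ is $L$-Lipschitz and vanishes for $|p|\geq R$. Let $\theta(p)\in[0,1]$ be the proportion of indices $j\in\{0,\dots,N-1\}$ with $2^j|p|<R$. Summing a geometric series, we find
$$\Big|\frac1N\sum_{j=0}^{N-1}g_\kappa(2^jp)-\theta(p)g_\kappa(0)\Big|\leq\frac{2LR}{N}.$$
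Fix $N$ so that the right hand side is at most $\eps/3$.

If $\sigma$ is a symbol of $\chi\in\cH$, then $2^{-j}\sigma(Q,2^jp;w)$ is a symbol of the conjugate of $\chi$ by the dilation of ratio $2^j$ in $p$. Let $\chi_j\in\cH$ be the $2^j$-th power of this conjugate, so that $\bar c(\chi_j;p)=\bar c(\chi;2^jp)$. Put $\Psi=\prod_{j=0}^{N-1}(\varphi_j)^k(\varphi_j')^k$ and $K=kN$. By (\ref{additive}), for large $k$ the function $\bar c_\kappa(\Psi;p)/K$ is within $\eps/3$ of the average above, hence within $\eps$ of $\theta(p)m(\kappa)$. Since $\theta(0)=1$, the proposition follows.
\end{proof}

\section{Independence of the metrics $d_\kappa$}\label{indep}

Throughout this section $n\geq2$. We first pass from periodic maps to compactly supported ones.

\begin{prop}\label{compact}
For every elementary $m$ and every $\eps>0$ there is $\Phi\in\Ham(\R^{2n})$ with $|c^+_\kappa(\Phi)-m(\kappa)|\leq2\eps$ and $|c^-_\kappa(\Phi)|\leq2\eps$ for all $\kappa$.
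\end{prop}

\begin{proof}
Take $\Psi$ and $K$ from Proposition \ref{average}. Write $\Psi=\varphi_{h_r}\cdots\varphi_{h_1}$, with periodic steps vanishing for $|p|\geq R$, and put $\Psi_s=\varphi_{sh_r}\cdots\varphi_{sh_1}$ for $s\in[0,1]$. Below, $C$ denotes constants that depend only on $\Psi$ and these steps. By (\ref{word}) we have $|c^\pm(\Psi_s;p)|\leq C$. Hence $|c^\pm(\Psi^l\Psi_s;p)-l\,\bar c(\Psi;p)|\leq C$ for all $l\geq0$, by (\ref{triangle}) and (\ref{sandwich}). By (P4) and Lemma \ref{depth}, every symbol $\sigma$ of $\Psi^l\Psi_s$ satisfies
\begin{equation}\label{frozen}
|\ell(\sigma(Q,p;\cdot))-l\,\bar c(\Psi;p)|\leq C,\qquad\beta(\sigma(Q,p;\cdot))\leq C.
\end{equation}

Fix a large integer $J$ and a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\chi_i(Q)=\chi(\delta|Q|-i)$ for $i=1,\dots,J$. For small $\delta>0$ the functions $\chi_ih_j$ are compactly supported steps. Let $\Phi\in\Ham(\R^{2n})$ be obtained by applying them in the lexicographic order of $(i,j)$. Its symbol (\ref{word}) is
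$$\sigma_\Phi(Q,p;w)=\cQ(w)+\sum_{i,j}\chi_i(Q+A_{ij}w)\,h_j(Q+A_{ij}w,\ p+A'_{ij}w).$$

Fix $(Q,p)$, and let $f(w)$ be obtained from this expression by replacing $\chi_i(Q+A_{ij}w)$ with $\chi_i(Q)$. The sequence $(\chi_i(Q))_i$ has the form $(0,\dots,0,s,1,\dots,1)$. So $f$ is the fiber over $(Q,p)$ of a symbol of $\Psi^l\Psi_s$, for some $0\leq l\leq J-1$, and $l=J-1$ if $Q=0$. The critical points of all convex combinations of $f$ and $\sigma_\Phi(Q,p;\cdot)$ lie in a ball $\{|w|\leq r_J\}$ independent of $Q$, $p$ and $\delta\leq1$. Fix $\delta$ so small that the two functions differ by at most $1$ on this ball, for all $(Q,p)$. By Lemma \ref{speed}, the estimates (\ref{frozen}) then hold for $\sigma_\Phi(Q,p;\cdot)$, with this $l$ and a larger $C$.

Write $\sigma_\Phi=\cQ+B$. We have $|\nabla\cQ|>|\nabla_wB|$ outside a fixed ball in $w$, and $B$ vanishes on that ball when $(Q,p)$ is far from the origin. Multiplying $B$ by a cut-off function of $(Q,p)$, equal to $1$ on a large enough ball, therefore creates no new fiber critical points. The result is a g.f.q.i. $S$ of $\Phi$ over $S^{2n}$. Each fiber $S_b$ is either a fiber of $\sigma_\Phi$, or has $0$ as its only critical value. By Proposition \ref{average}, for all $b$,
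$$-\eps KJ-C\leq\ell(S_b)\leq(m(\kappa)+\eps)KJ+C,\qquad\beta(S_b)\leq C,$$
and $\ell(S_{(0,0)})\geq(m(\kappa)-\eps)K(J-1)-C$. Lemma \ref{local} and (P4) now give
$$|c^+_\kappa(\Phi)-m(\kappa)KJ|\leq\eps KJ+C',\qquad-\eps KJ-C'\leq c^-_\kappa(\Phi)\leq0,$$
with $C'$ independent of $J$ and $\kappa$. Take $J$ with $C'\leq\eps KJ$, and conjugate $\Phi$ by the homothety of ratio $(KJ)^{-1/2}$.
\end{proof}

\begin{thm}\label{sympl}
Let $a:\cP\to[0,\infty)$ satisfy $a(\kappa)=a(0)$ for all but finitely many $\kappa$. For every $\eps>0$ there is $\varphi\in\Ham(\R^{2n})$ with $|c^+_\kappa(\varphi)-a(\kappa)|<\eps$ and $-\eps<c^-_\kappa(\varphi)<0$ for all $\kappa$.
\end{thm}

\begin{proof}
Let $P$ be a finite non-empty set of primes outside of which $a=a(0)$. The indicator functions of $\cP\setminus P$ and of the single elements of $P$ are elementary, have disjoint supports, and $a$ is a non-negative combination of them. Realize each summand by Proposition \ref{compact} and a homothety, with very small error, and compose the resulting maps. For a given $\kappa$, all the factors except at most one have very small $c^+_\kappa-c^-_\kappa$. By (\ref{triangle}) the product satisfies $|c^+_\kappa-a(\kappa)|<\eps/2$ and $|c^-_\kappa|<\eps/2$.

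Now compose with $\varphi_h$, where $h\neq0$ is a compactly supported step with $-\eps/2<h\leq0$, supported where $|Q|$ is very large. This changes $c^\pm_\kappa$ by less than $\eps/2$. Over a minimum point of $h$ the new generating function has $\min h$ as its only fiber critical value, so $c^-_\kappa<0$ by (P4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Apply Theorem \ref{sympl} with $a=m-3/2$ and $\eps=1/2$. The lift $\phi\in\cG$ of $\varphi$ has $\lceil c^+_\kappa(\phi)\rceil=m(\kappa)-1$ and $\lfloor c^-_\kappa(\phi)\rfloor=-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The numbers $c^\pm_\kappa(\phi)$ are critical values of a single function, so $d_P$ is finite. It inherits the other listed properties from the $d_\kappa$. If $\kappa\in P\setminus P'$, apply Theorem \ref{main}(i) with $m(\kappa)$ large and $m=2$ elsewhere. This proves (i). For (ii), make $m$ large at a prime $\kappa'\neq\kappa$ and equal to $2$ elsewhere, and use that $d_{\kappa'}$ is bounded by a multiple of the fragmentation metric (\cite{SS}, or Remark \ref{frag} below). For (iii), argue in the same way with Theorem \ref{sympl}, using that $c^+_{\kappa'}-c^-_{\kappa'}$ is at most the Hofer norm \cite{V1}.
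\end{proof}

\begin{rmk}\label{necessary}
\textup{Let $S$ be a g.f.q.i. of $\Gamma_\phi$. At a regular value $t$ the pair $(S^t,S^{-\infty})$ has finite type, so $i_t$ has the same rank in characteristic $0$ and in all large prime characteristics. Hence $c^\pm_\kappa(\phi)\to c^\pm_0(\phi)$ as $\kappa\to\infty$, and $d_0(\phi,\id)\leq d_\kappa(\phi,\id)\leq d_0(\phi,\id)+2$ for all but finitely many $\kappa$.}
\end{rmk}

\section{The case of $\R^2\times S^1$}\label{dim3}

The example of Section \ref{example} needs trees with at least three branches in $\R^n$. For $n=1$ no such example exists, because of the following result.

\begin{thm}[\cite{CP}]\label{cp}
Let $S$ be a g.f.q.i. of a Legendrian curve in $J^1S^1$ that is Legendrian isotopic to the 0-section. Then $\ell_\kappa(S_b)$ and $\beta_\kappa(S_b)$ do not depend on $\kappa$, for every $b\in S^1$.
\end{thm}

This is a restatement of two theorems of \cite{CP}, as we now recall. By (P1) we may assume that the front and the point $b$ are generic. Over any field, the Barannikov normal form \cite{Ba} pairs up all the critical points of $S_b$ but one. The unpaired critical value is $\ell(S_b)$, and the largest difference of two paired values is $\beta(S_b)$. Pair the remaining point with an auxiliary horizontal strand far above the front. Chekanov and Pushkar' prove that, as $b$ varies, these pairings form a positive pseudo-involution (a normal ruling) of the front. They also prove that the number of positive pseudo-involutions is a Legendrian isotopy invariant. For two horizontal strands this number is $1$, so the pairing is the same for all fields.

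\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $\phi\in\cG$, let $S$ be a g.f.q.i. of $\Gamma_\phi$ over $S^2\times S^1$, and put $E=d_{\kappa'}(\phi,\id)$. In (\ref{graph}) the point $(x,y,z)$ can be recovered from the first six coordinates. So $S$ generates an embedded Lagrangian, and (P4) and Lemma \ref{depth} give
\begin{equation}\label{fib}
c^-_{\kappa'}(\phi)\leq\ell_{\kappa'}(S_b)\leq c^+_{\kappa'}(\phi),\qquad\beta_{\kappa'}(S_b)\leq E
\end{equation}
for all $b$. Fix $(x,z)$, and restrict $S$ to the circle in $S^2\times S^1$ that compactifies $\{x\}\times\R\times\{z\}$. The projection of $\Gamma_\phi$ to $(x,z)$ is a submersion, so this restriction is a g.f.q.i. It generates the compactification of the curve
$$y\mapsto\big(\phi_2;\ x-\phi_1;\ x\phi_2-\phi_1\phi_2+\phi_3-z\big).$$
This curve is embedded because $\phi$ is injective, and an isotopy from $\phi$ to the identity gives a Legendrian isotopy to the 0-section. These circles cover $S^2\times S^1$. By Theorem \ref{cp} we may therefore replace $\ell_{\kappa'}$ and $\beta_{\kappa'}$ with $\ell_\kappa$ and $\beta_\kappa$ in (\ref{fib}). Lemma \ref{local} yields $c^+_\kappa(\phi)\leq c^+_{\kappa'}(\phi)+4E$ and $c^-_\kappa(\phi)\geq c^-_{\kappa'}(\phi)-4E$. Since $E$ is an integer, $d_\kappa(\phi,\id)\leq9E$.
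\end{proof}

\section{Stable boundedness}\label{stable}

Let $n\geq1$, and let $\nu$ be the distance to the identity in a bi-invariant metric on $\cG$. We use two known results. Rybicki \cite{R} proved that $\cG(\cU)$ is perfect for every connected open set $\cU$. By \cite[Theorem 2.2]{BIP}, if $H$ is a subgroup and the subgroups $f^jHf^{-j}$, $0\leq j\leq r$, commute pairwise, then every product of $r$ commutators of elements of $H$ has norm at most $14\,\nu(f)$. Together they give the following.

\begin{lemma}\label{bip}
Let $\cU$ be open and connected. Suppose that for every $r$ there is $f\in\cG$ with $\nu(f)\leq e$ such that $\cU,f(\cU),\dots,f^r(\cU)$ are pairwise disjoint. Then $\nu\leq14e$ on $\cG(\cU)$.
\end{lemma}

\begin{lemma}\label{slab}
There is a constant $C_0$ with the following property. If $H:\R^{2n}\to\R$ is compactly supported and $|H-\langle y,\partial_yH\rangle|\leq E$, then the time-1 map of the contact Hamiltonian $H$ has norm at most $2C_0\lceil10E\rceil$.
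\end{lemma}

\begin{proof}
On any compact subset of $\R^{2n}\times(-\frac12,\frac12)$, the contraction $(x,y,z)\mapsto(tx,ty,t^2z)$ with $0<t\leq1$ agrees with an element of $\cG$. Taking $t=1/2$, we find one element $f\in\cG$ and a small ball $\mathcal D$ near the origin whose images $f^j(\mathcal D)$, $j\geq0$, are pairwise disjoint. By Lemma \ref{bip}, $\nu$ is bounded on $\cG(\mathcal D)$ by some $C_0$. A rotation of $S^1$, a contraction and transitivity of $\cG$ allow us to move any compact subset of $\R^{2n}\times(S^1\setminus\{z_0\})$ into $\mathcal D$. Hence $\nu\leq C_0$ on $\cG(\R^{2n}\times(S^1\setminus\{z_0\}))$ for every $z_0$.

The flow $f_t$ of $H$ satisfies $\dot z=H-\langle y,\partial_yH\rangle$, so it changes $z$ by at most $1/10$ up to time $\tau=1/\lceil10E\rceil$. Let $g_t$ be the flow of $\rho(z)H$, where $\rho=1$ for $|z|\leq3/10$ and $\rho$ is supported in $|z|<1/2$. For $t\leq\tau$ the isotopy $g_t^{-1}f_t$ is the identity on $\{|z|\leq1/5\}$. Thus $g_\tau$ and $g_\tau^{-1}f_\tau$ both have norm at most $C_0$. So $\nu(f_\tau)\leq2C_0$, and the lemma follows from $f_1=f_\tau^{1/\tau}$.
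\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Write $x=(x_1,x')$ and $y=(y_1,y')$. A disc of area $R$ can be moved into the rectangle $(0,1)\times(-R,R)$ by a Hamiltonian isotopy of the plane. Cutting off and lifting this isotopy, we see that every element of $\cG(Z(R)\times S^1)$ is conjugate to an element of $\cG(\cU)$, where
$$\cU=\{\,0<x_1<1,\ |y_1|<R,\ |x'|<L_0,\ |y'|<L_0\,\}\times S^1$$
for some $L_0$. Let $\chi$ be supported in $(-2,2)$ and equal to $1$ on $[-1,1]$, and put
$$H=-y_1\,\chi(y_1/R)\,\chi(|x|/L)\,\chi(|y'|/L).$$
Where the cut-offs equal $1$, the flow of $H$ is the translation with unit speed in $x_1$. Given $r$, for large $L$ its time-1 map $f$ thus makes $\cU,f(\cU),\dots,f^r(\cU)$ pairwise disjoint. On the other hand
$$|H-\langle y,\partial_yH\rangle|\leq4R\sup_t|t\chi'(t)|$$
when $0\le\chi\le1$, independently of $L$. By Lemmas \ref{slab} and \ref{bip}, $\nu\leq C(R+1)$ on $\cG(\cU)$, with $C$ depending only on $\nu$. Finally, every $\phi\in\cG$ lies, together with all its powers, in some $\cG(Z(R)\times S^1)$. So $\nu(\phi^k)$ is bounded in $k$.
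\end{proof}

\begin{rmk}\label{frag}
\textup{The fragmentation norm of $\phi$ is the least number of factors needed to write $\phi$ as a product of elements of groups $\cG(\cU)$, with $\cU$ a Darboux ball. Each such factor is conjugate into $\cG(\mathcal D)$. So $\nu$ is at most $C_0$ times the fragmentation norm (compare \cite{FPR}).}
\end{rmk}

\begin{thebibliography}{MVZ}

\bibitem[A]{A} P.-A. Arlove, \textit{Geodesics of norms on the contactomorphisms group of $\R^{2n}\times S^1$}, arXiv:2205.09563.

\bibitem[Ba]{Ba} S. Barannikov, \textit{The framed Morse complex and its invariants}, Adv. Soviet Math. 21 (1994).

\bibitem[B]{B} M. Bhupal, \textit{A partial order on the group of contactomorphisms of $\R^{2n+1}$ via generating functions}, Turkish J. Math. 25 (2001).

\bibitem[BIP]{BIP} D. Burago, S. Ivanov and L. Polterovich, \textit{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008).

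\bibitem[Ch1]{Ch1} M. Chaperon, \textit{Une id\'ee du type ``g\'eod\'esiques bris\'ees'' pour les syst\`emes hamiltoniens}, C. R. Acad. Sci. Paris 298 (1984).

\bibitem[Ch2]{Ch2} M. Chaperon, \textit{On generating families}, in: The Floer Memorial Volume, Birkh\"auser, 1995.

\bibitem[C]{C} Yu. Chekanov, \textit{Critical points of quasi-functions and generating families of Legendrian manifolds}, Funct. Anal. Appl. 30 (1996).

\bibitem[CP]{CP} Yu. Chekanov and P. Pushkar', \textit{Combinatorics of fronts of Legendrian links and the Arnol'd 4-conjectures}, Russian Math. Surveys 60 (2005), 95--149.

\bibitem[CS]{CS} V. Colin and S. Sandon, \textit{The discriminant and oscillation lengths for contact and Legendrian isotopies}, J. Eur. Math. Soc. 17 (2015).

\bibitem[FPR]{FPR} M. Fraser, L. Polterovich and D. Rosen, \textit{On Sandon-type metrics for contactomorphism groups}, Ann. Math. Qu\'e. 42 (2018).

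\bibitem[GV]{GV} S. Guillermou and N. Vichery, \textit{Viterbo's spectral bound conjecture for homogeneous spaces}, preprint (2022).

\bibitem[KaS]{KaS} Y. Kawamoto and E. Shelukhin, \textit{Spectral invariants over the integers}, arXiv:2310.19033.

\bibitem[KiS]{KiS} A. Kislev and E. Shelukhin, \textit{Bounds on spectral norms and barcodes}, Geom. Topol. 25 (2021).

\bibitem[MVZ]{MVZ} A. Monzner, N. Vichery and F. Zapolsky, \textit{Partial quasimorphisms and quasistates on cotangent bundles, and symplectic homogenization}, J. Mod. Dyn. 6 (2012).

\bibitem[R]{R} T. Rybicki, \textit{Commutators of contactomorphisms}, Adv. Math. 225 (2010).

\bibitem[S1]{S1} S. Sandon, \textit{Contact homology, capacity and non-squeezing in $\R^{2n}\times S^1$ via generating functions}, Ann. Inst. Fourier 61 (2011).

\bibitem[S2]{S2} S. Sandon, \textit{An integer valued bi-invariant metric on the group of contactomorphisms of $\R^{2n}\times S^1$}, arXiv:0910.5632.

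\bibitem[SS]{SS} B. Serraille and V. Stojisavljevi\'c, \textit{On certain $C^0$-aspects of contactomorphism groups}, arXiv:2411.11422.

\bibitem[Sh]{Sh} E. Shelukhin, \textit{Symplectic cohomology and a conjecture of Viterbo}, Geom. Funct. Anal. 32 (2022).

\bibitem[Si]{Si} J.-C. Sikorav, \textit{Syst\`emes hamiltoniens et topologie symplectique}, ETS Editrice, Pisa, 1990.

\bibitem[SV]{SV} A. Sorrentino and C. Viterbo, \textit{Action minimizing properties and distances on the group of Hamiltonian diffeomorphisms}, Geom. Topol. 14 (2010).

\bibitem[Th]{Th} D. Th\'eret, \textit{A complete proof of Viterbo's uniqueness theorem on generating functions}, Topology Appl. 96 (1999).

\bibitem[V1]{V1} C. Viterbo, \textit{Symplectic topology as the geometry of generating functions}, Math. Ann. 292 (1992).

\bibitem[V2]{V2} C. Viterbo, \textit{Symplectic homogenization}, J. \'Ec. polytech. Math. 10 (2023).

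\bibitem[V3]{V3} C. Viterbo, \textit{Inverse reduction inequalities for spectral numbers and applications}, arXiv:2203.13172.

\bibitem[W]{W} Q. Wei, \textit{Subtleties of the minmax selector}, arXiv:1112.5272.

\bibitem[Z]{Z} F. Zapolsky, \textit{Geometry of contactomorphism groups, contact rigidity, and contact dynamics in jet spaces}, Int. Math. Res. Not. (2013).

\end{thebibliography}

\end{document}
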